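# The normal concentration of divisors: a counterexample to the Ford–Green–Koukoulopoulos conjecture and a nearly matching upper bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Erdős–Hooley function satisfies $(\log\log n)^{0.3552}\le\Delta(n)\le(\log\log n)^{0.359}$ for almost all $n$. The best previous exponents were $0.35332\ldots$ and $0.61024\ldots$. Our lower bound disproves the conjecture of Ford, Green and Koukoulopoulos that the former is sharp.

## 1. Introduction

Let
$$\Delta(n)=\max_{u\in\mathbb R}\#\{d\mid n:\ e^u<d\le e^{u+1}\}.$$
Maier and Tenenbaum [8] proved Erdős's conjecture that $\Delta(n)>1$ for almost all $n$. The known bounds for almost all $n$ have the form $(\log\log n)^{\theta+o(1)}$, with the following exponents.

| Source | Lower exponent | Upper exponent |
|---|---|---|
| Maier–Tenenbaum [9] | $0.33827\ldots$ | $\log 2=0.69314\ldots$ |
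| Ford–Green–Koukoulopoulos [5] | $\eta=0.35332277\ldots$ | |
| de la Bretèche–Tenenbaum [1] | | $0.61024\ldots$ |

The constant $\eta$ comes from a problem on random sumsets. Let $\mathbf A\subset\mathbb N$ contain each $a$ independently with probability $1/a$. Let $\beta_k$ be the supremum of those $c<1$ for which, with probability tending to $1$ as $D\to\infty$, the set $\mathbf A\cap[D^c,D]$ has $k$ distinct subsets with equal sums. Put
$$\zeta_-=\liminf_{k\to\infty}\frac{\log k}{\log(1/\beta_k)},\qquad \zeta_+=\limsup_{k\to\infty}\frac{\log k}{\log(1/\beta_k)}.$$
Ford, Green and Koukoulopoulos proved $\zeta_-\ge\eta$. They conjectured that $\zeta_-=\zeta_+=\eta$ [5, Conjecture 1], and that $\Delta(n)=(\log\log n)^{\eta+o(1)}$ for almost all $n$. We show that both statements are false, and we reduce the gap between the exponents from about $0.257$ to less than $0.004$.

Let $z=0.35523\ldots$ be the solution of $(1/6)^z+(3/25)^z=1$. Note that $14/39=0.35897\ldots$.

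**Theorem 1.** *For every $\varepsilon>0$ and almost all $n$,*
$$(\log\log n)^{z-\varepsilon}\le\Delta(n)\le(\log\log n)^{14/39+\varepsilon}.$$

**Theorem 2.** *For $k\ge2$ we have $k^{-1/z}\ll\beta_k\le k^{-39/14}$. In particular $\zeta_-\ge z>\eta$.*

Let $\alpha_k$ be the supremum of those $\alpha$ for which almost all $n$ have divisors $d_1<\dots<d_k\le d_1(1+(\log n)^{-\alpha})$. The recent preprints [6, 7] show that $\alpha_k=\beta_k/(1-\beta_k)$. Combined with that identity, Theorem 2 gives
$$k^{-2.816}\ll\alpha_k\ll k^{-2.785}.$$
The previous upper bound was $\alpha_k\le(\log2)/(k+1)$ for $k\geq 3$ [9]. We do not determine the exact exponent of $\Delta$, or prove that one exists.

**Method.** We use the two-sided scheme for random sumsets of Brito, Fowler, Junge and Levy [2], which builds on [3, 8, 10].

- To produce many equal sums, one restricts to a typical event and uses an $L^2$ bound to show that the vectors of differences fill a positive proportion of a box. A few fresh large elements then cancel the differences.
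- To exclude equal sums, one uses a quenched first moment, conditioning on the small summands.

From [5] we take the ideas of working with membership patterns modulo constants, measuring them by entropy, and selecting pivot elements greedily.

Two ingredients are new. For the lower bound we use an *unbalanced* tree, whose siblings split at different scales, and a measure for which the entropy condition can be checked one node at a time. For the upper bound we prove a Kraft-type inequality for all clusters of divisors at once, and apply it at every node of a cluster's splitting tree.

Besides classical prime number estimates and standard probability, the proofs of Theorems 1 and 2 use only two published results.

**(F)** [5, Theorem 3]. For every $\varepsilon>0$, almost all $n$ satisfy $\Delta(n)\ge(\log\log n)^{\zeta_+-\varepsilon}$.

**(K)** The Kubilius model [4, Chapter 3]. Let $\mathbf P$ contain each prime $p$ independently with probability $1/p$. For every $\varepsilon>0$ there is $u$ such that, for large $x$ and uniformly random $n\le x$, the sets $\{p\le x^{1/u}:p\mid n\}$ and $\mathbf P\cap[2,x^{1/u}]$ are within $\varepsilon$ in total variation.

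Sections 2 and 3 are independent, and each has its own notation.

## 2. The lower bound

### 2.1. An integral inequality

Put $\lambda_0=1/6$, $\lambda_1=3/25$ and $r=3/8$. For a finite binary word $v$, let $c_v$ be the product of the $\lambda_j$ over its letters $j$. For $0<x\le1$ and $j\in\{0,1\}$, let $n_j(x)$ count the words $v$ beginning with $j$ for which $c_v\ge x$. Put $q_j(x)=r^{n_j(x)}$.

The entropy of the distribution $(\frac38,\frac5{16},\frac5{16})$ is
$$\phi=\tfrac38\log\tfrac83+\tfrac58\log\tfrac{16}5=1.094780\ldots.$$
Put $\psi=\log4-\phi=0.291514\ldots$ and
$$\Phi(q_0,q_1)=q_0q_1\phi+(q_0+q_1-2q_0q_1)\log2=(q_0+q_1)\log2-\psi q_0q_1.$$
Since $\psi<\log2$, the function $\Phi$ increases in each variable on $[0,1]^2$. Hence $f(x)=\Phi(q_0(x),q_1(x))$ is nondecreasing. It equals $\phi$ on $(1/6,1]$.

**Lemma 3.** $\int_0^1f>1$.

*Proof.* Put $Q=\int_0^1q_0q_1$ and $\lambda=\lambda_0+\lambda_1=43/150$. We have $q_j(x)=1$ for $x>\lambda_j$, and $q_j(\lambda_jx)=rq_0(x)q_1(x)$ for $x\le1$. Thus $\int_0^1 q_j=1-\lambda_j+\lambda_jrQ$, and
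$$\int_0^1f=(2-\lambda)\log2-(\psi-\lambda r\log2)Q.$$
List the numbers $c_v$, over nonempty words $v$, as $x_1\ge x_2\ge\cdots$. Then
$$Q=1-(1-r)\sum_{i\ge1}r^{i-1}x_i.$$
The first six $x_i$ are $\frac16,\frac3{25},\frac1{36},\frac1{50},\frac1{50},\frac9{625}$, and these give $Q<0.864294$. Also $(2-\lambda)\log2>1.187592$ and $0<\psi-\lambda r\log2<0.217001$. So $\int_0^1f>1.00003$. ∎

Fix absolute constants $\kappa,\delta\in(0,1/6)$ with $\int_\kappa^1f\ge1+3\delta$. Since $f1_{(\kappa,1]}$ is nondecreasing,
$$\int_{\max(\kappa,1-t)}^1f\ge(1+3\delta)t\qquad(0\le t\le1).\tag{1}$$
In particular $\phi\ge1+3\delta$.

Fix $\tau\in(0,1)$. Call the words in $V=\{v:c_v\ge\tau\}$ *nodes*, and put $m=|V|$. The children of $v$ are $v0$ and $v1$. Children of nodes that are not themselves nodes are *leaves*. There are $m+1$ leaves, and the sum of $c_v^z$ over them is $1$. Therefore $m+1>\tau^{-z}$.

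**Proposition 4.** *Put $c=\kappa\tau$. With probability tending to $1$ as $D\to\infty$, the set $\mathbf A\cap[D^c,D^2]$ has $m+1$ distinct subsets with equal sums.*

Taking $\tau=k^{-1/z}$ gives $\beta_k\ge\frac\kappa2k^{-1/z}$. Together with (F), this proves the lower bounds in Theorems 1 and 2. The rest of this section proves Proposition 4.

### 2.2. Random patterns

A *pattern* is a function $\omega$ from the leaves to $\{0,1\}$. Its *difference vector* $\xi\in\{0,\pm1\}^V$ is given by
$$\xi(v)=\omega(v0\,0\cdots0)-\omega(v1\,0\cdots0),$$
where we append zeros, possibly none, until we reach a leaf. The linear map $\omega\mapsto\xi$ has the constants as its kernel.

Let $\Xi$ be the set of difference vectors of patterns. The indicator of the leaves at or below $v1$ has difference vector $-e_v$, and its complement has difference vector $e_v$.

It suffices to assign vectors $\xi_a\in\Xi$ to the elements $a\in\mathbf A\cap[D^c,D^2]$ so that
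$$\sum_a a\xi_a=0,\qquad\text{and each } e_v \text{ occurs among the } \pm\xi_a.\tag{2}$$
Indeed, choose corresponding patterns $\omega_a$. The sets $\{a:\omega_a(l)=1\}$, indexed by the leaves $l$, then have equal sums. They are distinct, because the pattern for $\pm e_v$ separates any two leaves whose last common ancestor is $v$.

Order $V$ so that every node comes after its descendants. Given $s>0$, call a node $v$ *active* if $c_v\ge s$. We construct a random $\xi\in\Xi$ by processing the nodes in order. At $v$ we choose the pattern on the leaves below $v$, identifying the two constant patterns. Call $v$ *flat* if this pattern is constant. Leaves and inactive nodes are declared flat. At an active node we use fresh randomness as follows.

- If both children are flat, make $v$ flat with probability $3/8$. Otherwise give the children the constant values $(1,0)$ or $(0,1)$, each with probability $5/16$.
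- If exactly one child is flat, give it the constant value $0$ or $1$, each with probability $1/2$.
- If neither child is flat, there is no choice to make.

Let $\pi_v$ be the probability of the choice made at $v$, with $\pi_v=1$ if there is no choice. The pattern below $v$, modulo constants, determines and is determined by the coordinates of $\xi$ at $v$ and its descendants. So $\pi_v$ is the conditional probability of the observed $\xi(v)$ given the earlier coordinates. If $v$ is inactive then $\xi(v)=0$.

The children of an active node $v$ are flat independently. The child $vj$ is flat with probability $r^n$, where $n\le n_j(s/c_v)$ is the number of active nodes at or below it. By the monotonicity of $\Phi$,
$$\mathbb E\log(1/\pi_v)\ge f(s/c_v).\tag{3}$$

### 2.3. The differences fill a box

Fix a small $\varepsilon>0$ and a large integer $J$. Put $K=\lceil m/\varepsilon\rceil$ and $R=3(m+1)K$. Throughout, $D$ is large in terms of $\tau,\varepsilon,J$. Implied constants may depend on $\tau$ and $\varepsilon$, but not on $J$ unless indicated.

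For $0\le j\le J$ define
$$N_{v,j}=R^j\lfloor D^{c_v}\rfloor,\qquad Z_j=\bigcup_{v\in V}(N_{v,j},N_{v,J}],\qquad B_j=\bigl(\mathbf A\cap(D^c,D^2]\bigr)\setminus Z_j.$$
The elements of $Z_j$ are held in reserve. Fix $j<J$ and write $N_v=N_{v,j}$.

Give each $a\in B_j$ an independent random vector $\xi_a$ as in §2.2, the active nodes being those with $a\le N_v$. Write $\pi_v(a)$ for the corresponding probabilities. For integers $0\le u\le\log N_v$, put
$$I_v(u)=\sum_{a\in B_j,\ N_ve^{-u}<a\le N_v}\log(1/\pi_v(a)).$$

We claim that $\mathbb EI_v(u)\ge(1+2\delta)u$. Choose $\kappa'>0$ sufficiently small in terms of $\tau$.

If $1\le u\le\kappa'\log D$, the range of summation lies above $D^c$ and avoids $Z_j$. Throughout it, $v$ is active and its children are not. Thus $\mathbb EI_v(u)=\phi u+o(1)$.

If $u>\kappa'\log D$, discard the integers in $Z_0$, whose reciprocal sum is $O_J(1)$. For the remaining $a$, inequality (3) applies with $s=\log a/\log D$. Since $c/c_v\le\kappa$, comparison with the integral (1) gives $\mathbb EI_v(u)\ge(1+3\delta)u-O_J(1)$. This proves the claim.

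For $u\ge1$, the variable $I_v(u)$ is a sum over integers $a$ of independent variables with values in $[0,2]$. Their second moments sum to at most $8u$. Chernoff's bound gives
$$\mathbb P\bigl(I_v(u)<(1+\delta)u\bigr)\le e^{-\delta^2u/16}.$$
Hence there is $C=C(\tau,\varepsilon)$ such that, with probability at least $1-\varepsilon$,
$$I_v(u)\ge(1+\delta)u-C\qquad\text{for all }v\text{ and }u.\tag{4}$$
Call an assignment $(\xi_a)$ *good* if (4) holds. For $\sigma\in\mathbb Z^V$ define
$$\nu(\sigma)=\mathbb P\Bigl((\xi_a)\text{ is good and }\sum_a a\xi_a=\sigma\Bigm|B_j\Bigr).$$

**Lemma 5.** $\mathbb E\sum_\sigma\nu(\sigma)^2\ll\prod_vN_v^{-1}$.

*Proof.* The left side is the sum of $\mathbb P(B_j=B)\,\mathbb P(\xi)\,\mathbb P(\xi')$ over sets $B$ and good assignments $\xi,\xi'$ on $B$ satisfying
$$\sum_{a\in B}ad_a=0,\qquad\text{where } d_a=\xi_a-\xi'_a.\tag{5}$$
Scan $B$ in decreasing order. Call $a$ a *pivot* if $d_a$ is outside the span of the vectors already seen. Let the pivots be $a_1>\dots>a_t$, where $0\le t\le m$, and let $B^\circ$ be the rest of $B$.

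The *leading position* of a nonzero vector is its first nonzero coordinate, in our order on $V$. The vectors of an $i$-dimensional subspace have exactly $i$ leading positions. So each pivot $a_i$ adds one new leading position $v_i$ to the span. Since $d_a(v)=0$ for $a>N_v$, we have $a_i\le N_{v_i}$.

For $v=v_i$ put
$$u_v=\lfloor\log(N_v/a_i)\rfloor,\qquad W_v=\operatorname{span}(d_{a_1},\dots,d_{a_{i-1}}).$$
For all other $v$ put $u_v=\lfloor\log N_v\rfloor$ and $W_v=\operatorname{span}(d_{a_1},\dots,d_{a_t})$. In both cases, no vector of $W_v$ has leading position $v$.

Fix $t$ and the sequence of pairs $(\xi_{a_i},\xi'_{a_i})$. There are $O(1)$ possibilities, and they determine all $v_i$ and $W_v$. Fix also the integers $u_v$. Given $B^\circ$ and the two assignments on $B^\circ$, equation (5) determines the pivots, by linear independence. Moreover
$$\mathbb P(B_j=B)=\mathbb P(B_j=B^\circ)\prod_{i\le t}\frac1{a_i-1}\ll\mathbb P(B_j=B^\circ)\prod_v\frac{e^{u_v}}{N_v}.\tag{6}$$

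Call a pair $(a,v)\in B^\circ\times V$ *forced* if $N_ve^{-u_v}<a\le N_v$. For such a pair $d_a\in W_v$. Two vectors of $W_v$ that agree before $v$ also agree at $v$. Thus $\xi'_a(v)$ is determined by $\xi_a$ and the earlier coordinates of $\xi'_a$.

Now $\xi'$ is good, and the pivots contribute at most $2m$ to each sum in (4). Writing $\pi'_v(a)$ for the conditional probabilities of $\xi'$, we get
$$\mathbb P(\xi')\ll\prod_ve^{-(1+\delta)u_v}\prod_{(a,v)\in B^\circ\times V\text{ unforced}}\pi'_v(a).$$
For fixed $B^\circ$ and $\xi|_{B^\circ}$, the last product sums to at most $1$ over the possible $\xi'|_{B^\circ}$. To see this, sum out the coordinates in reverse order. A forced coordinate has at most one value, and the probabilities of an unforced coordinate sum to $1$.

Finally sum over $\xi|_{B^\circ}$ and $B^\circ$, using (6) and $\mathbb P(\xi)\le\mathbb P(\xi|_{B^\circ})$. The result is $\ll\prod_ve^{-\delta u_v}/N_v$. Summing over the $u_v$ proves the lemma. ∎

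Define
$$S_j=\Bigl\{\sum_{a\in B_j}a\xi_a:\ \xi_a\in\Xi\Bigr\}\cap\prod_v[-KN_v,KN_v].$$
By Markov's inequality, with probability at least $1-4\varepsilon$ all of the following hold:
$$\sum_\sigma\nu(\sigma)\ge\frac12,\qquad\sum_\sigma\nu(\sigma)^2\ll\prod_vN_v^{-1},\qquad\sum_{a\in\mathbf A,\ a\le N_v}a\le KN_v\ \ \text{for all }v.$$
The last condition puts the support of $\nu$ inside $S_j$. By Cauchy–Schwarz, there is $c'=c'(\tau,\varepsilon)>0$ such that the event
$$G_j=\Bigl\{|S_j|\ge c'\prod_vN_v\Bigr\}$$
has probability at least $1-4\varepsilon$. This event depends only on $B_j$.

### 2.4. Cancelling the differences

If $v$ is the $i$-th node, put $U_v=(3iKN_v,\,3(i+1)KN_v]$. For large $D$ these intervals are disjoint and lie in $Z_j\setminus Z_{j+1}$.

Condition on a value of $B_j$ for which $G_j$ holds. With probability $\gg1$, the first third of every $U_v$ meets $\mathbf A$. Condition on this, and on the least element $b_v$ of each $\mathbf A\cap U_v$. The larger integers in $U_v$ remain unexposed.

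Discard from $S_j$ the $o(\prod N_v)$ vectors having a zero coordinate. Taking absolute values of coordinates leaves $\gg\prod N_v$ distinct vectors $t\in\prod_v[1,KN_v]$. Let $X$ count those $t$ for which $b_v+t_v\in\mathbf A$ for every $v$. Then $\mathbb EX\gg1$. Also
$$X\le\prod_v|\mathbf A\cap(b_v,b_v+KN_v]|,$$
and the factors are independent with bounded second moments. So $\mathbb EX^2\ll1$, and $\mathbb P(X>0)\gg1$.

If $X>0$, assign the vectors $\pm e_v$ and $\mp e_v$ to $b_v+t_v$ and $b_v$. Choose the signs so as to cancel the corresponding element of $S_j$, and assign $0$ to all unused elements. This gives (2), and we say that trial $j$ *succeeds*.

Thus on $G_j$, trial $j$ succeeds with conditional probability at least some $p=p(\tau,\varepsilon)\in(0,1)$ given $B_j$. Its outcome is determined by $B_{j+1}$. Hence
$$1_{\{\text{no success before trial }j\}}\,(1-p)^{-\#\{i<j:\ G_i\text{ holds}\}}$$
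is a supermartingale. By Markov's inequality, at least $J/2$ of the events $G_j$ hold with probability at least $1-8\varepsilon$. So all trials fail with probability at most $8\varepsilon+(1-p)^{J/2}$. Let $D\to\infty$, then $J\to\infty$, then $\varepsilon\to0$. This proves Proposition 4. ∎

## 3. The upper bound

Let $a_1<a_2<\cdots$ be the logarithms of the primes in $\mathbf P$. A *cluster* is a finite nonempty family of finite sets $S\subset\mathbb N$ whose sums $\sum_{i\in S}a_i$ differ pairwise by at most $1$.

**Proposition 6.** *With probability tending to $1$ as $H\to\infty$, the following holds for every $N\ge1$: every cluster of subsets of $\{1,\dots,N\}$ has at most $2^H(2N)^{14/39}$ members.*

Fix $\gamma<1$ so close to $1$ that $e^{5\gamma}>147$, that $e^{-\gamma}<0.3714$, and that the finitely many strict inequalities in §3.3 remain valid. Put $\delta=(1-\gamma)/2$.

Let $E_h$ be the event that $a_i\ge e^{(\gamma+\delta)i}$ for all $H/2\le i\le h$. By Mertens' theorem and the strong law of large numbers, $\log a_i\sim i$ almost surely. So all $E_h$ hold with probability $1-o(1)$ as $H\to\infty$.

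Given $a_1,\dots,a_{h-1}$, the probability that $a_h=\log p$ is at most $1/p$. Suppose $h\ge H/2$, and let $I$ be an interval of length at most $4$ determined by $a_1,\dots,a_{h-1}$. Chebyshev's bound gives
$$\mathbb P(a_h\in I,\ E_h\mid a_1,\dots,a_{h-1})\ll e^{-(\gamma+\delta)h}.\tag{7}$$

### 3.1. Shapes

A *shape* is a finite nonempty family $F$ of finite subsets of $\mathbb N$ with empty intersection. Any such family without the last condition can be *reduced* to a shape by deleting its common elements. Reduction preserves cardinality and the property of being a cluster.

The *support* of $F$ is the union of its members. The *height* $h(F)$ is the largest element of the support. The *trivial* shape $\{\varnothing\}$ has height $0$.

Let $F$ have height $h>0$. Split it into the members that contain $h$ and those that do not. Let $I^+,I^-$ be the intersections of these two subfamilies, and let $F^+,F^-$ be their reductions. We call $F^\pm$ the *children* of $F$. They have smaller height, and they are clusters if $F$ is.

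The shape $F$ is determined by its ordered pair of children together with the *options* $(1_{I^+}(i),1_{I^-}(i))$ for $i\le h$. There are three cases.

- If $i$ lies in neither child's support, the possible options are $(0,0)$, $(1,0)$ and $(0,1)$. The first occurs exactly when $i\notin\operatorname{supp}F$.
- If $i$ lies in exactly one child's support, there are two possible options.
- If $i$ lies in both, there is one.

Fix a distinguished member of every shape. Let $S^\pm\in F$ be the union of $I^\pm$ with the distinguished member of $F^\pm$. The *relation* of $F$ is $R_F=1_{S^+}-1_{S^-}$. It satisfies $R_F(h)=1$, and if $F$ is a cluster then
$$\Bigl|\sum_{i\le h}R_F(i)a_i\Bigr|\le1.\tag{8}$$
If $i$ exceeds the heights of both children, then $R_F(i)$ determines the option at $i$. For such $i$, we have $R_F(i)\ne0$ exactly when $i\in\operatorname{supp}F$.

Define *admissible* shapes recursively. The trivial shape is admissible. A shape of height $h>0$ is admissible if it is a cluster, $h>H$, the event $E_h$ holds, and both children are admissible with heights at most $2h/3$. This property depends only on $a_1,\dots,a_h$.

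**Lemma 7.** *With probability $1-o(1)$, every shape that is a cluster and has support in $(H,\infty)$ is admissible.*

*Proof.* We may assume that all $E_h$ hold. It suffices to exclude a cluster of height $h>H$ having a child of height $g>2h/3$.

Such a cluster has members $S,S',S''$ for which the last nonzero coordinates of $1_S-1_{S'}$ and $1_S-1_{S''}$ are at $g$ and $h$ respectively. There are at most $7^g3^{h-g}$ such pairs of vectors. For each pair, the cluster condition confines $a_g$, and then $a_h$, to intervals of length $2$. By (7), the total probability is
$$\ll\sum_{h>H}\ \sum_{2h/3<g<h}7^g3^{h-g}e^{-\gamma(g+h)}\ll\sum_{h>H}(147e^{-5\gamma})^{h/3}=o(1).\qquad∎$$

### 3.2. A weighted first moment

A *code* for a nontrivial shape $F$ consists of a length $m\le h(F)$ and parameters $q_1,\dots,q_m\in(0,1)$. It assigns probabilities to the options at each $i\le m$:

- When there are three options, $(0,0)$ has probability $q_i$ and the others have probability $(1-q_i)/2$ each.
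- Otherwise the available options are equally likely.

Let $\ell_i$ be minus the logarithm of the probability of the option that $F$ takes at $i$. Put
$$w(F)=\exp\Bigl(1-\sum_{i\le m}(\ell_i-\gamma)\Bigr).$$
For fixed children and a fixed code,
$$\sum_{\text{options at }1,\dots,m}w=e^{1+\gamma m}.\tag{9}$$
The *standard code* has $m=h(F)$ and $q_i=e^{-\gamma}$ for all $i$.

Given an ordered pair of shapes, call the higher one $F_0$ and the other $F_1$. In a tie, $F_0$ is the first. We assign codes to the nontrivial members of the pair according to its type.

**Type I: the heights differ, or both are $0$.** The shape $F_1$ has the standard code. The shape $F_0$ has $m=h(F_0)$, with $q_i=0.3861$ for $i\in\operatorname{supp}F_1$ and $q_i=e^{-\gamma}$ otherwise.

**Type II: both heights equal $h>0$, and the relations differ somewhere above $2h/3$.** Let $g<h$ be the largest index at which they differ. Use the codes of Type I, except that $F_0$ has $m=g$.

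**Type III: both heights equal $h>0$, and the relations agree above $2h/3$.** Both shapes have $m=h$, with $q_i=0.38$ for $i\le2h/3$ and $q_i=0.3714$ for $i>2h/3$.

Define the deterministic weight of a pair recursively by
$$\Pi(F,F')=\prod_{j\in\{0,1\}:\ F_j\text{ nontrivial}}w(F_j)\,\Pi(F_j^+,F_j^-),$$
where $w(F_j)$ uses the code just assigned. The pair of trivial shapes has weight $1$. In the pair $(F,\{\varnothing\})$, the shape $F$ has the standard code.

**Lemma 8.** *With probability $1-o(1)$, we have $\Pi(F,F')\le1$ for all admissible $F,F'$.*

*Proof.* Let $Z_h$ be the total weight of the ordered pairs of admissible shapes with heights at most $h$. Then $Z_h=1$ for $h\le H$.

For $h>H$, let $Z'_h$ be the contribution to $Z_h-Z_{h-1}$ from Types I and II. Let $X_h$ be the sum of $w(F)\Pi(F^+,F^-)$ over admissible $F$ of height $h$, using the Type III code. Then
$$Z_h-Z_{h-1}\le Z_h'+X_h^2.$$
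We claim that
$$\mathbb E\bigl[(Z'_h+X_h)1_{Z_{h-1}\le2}\bigr]\ll e^{-\delta h}.\tag{10}$$

For any fixed code of length $h$, (7), (8) and (9) give
$$\mathbb E\Bigl[\sum_{F\text{ admissible},\ h(F)=h}w(F)\Pi(F^+,F^-)\Bigm|a_1,\dots,a_{h-1}\Bigr]\ll Z_{h-1}e^{-\delta h}.\tag{11}$$
This deals with $X_h$.

For Type I, fix the lower shape $F_1$. This fixes the code of $F_0$, so (11) applies. Then sum over admissible $F_1$ of height less than $h$, using $\sum\Pi(F_1,\{\varnothing\})\le Z_{h-1}$.

For Type II, fix $g\in(2h/3,h)$ and condition on $a_1,\dots,a_{g-1}$. The four children have heights less than $g$. Their admissibility is therefore already decided, and the two pairs of children have total weight at most $Z_{g-1}^2$.

Given the children, the pair $(F_0,F_1)$ is determined by the options of $F_1$ up to $h$ and those of $F_0$ up to $g$, because the relations agree above $g$. By (9), the sum of $w(F_0)w(F_1)$ over these options is $\ll e^{\gamma(g+h)}$.

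Subtracting the two instances of (8) confines $a_g$ to an interval of length at most $4$ determined by $a_1,\dots,a_{g-1}$. Either instance then confines $a_h$. By (7), each pair is admissible with conditional probability $\ll e^{-(\gamma+\delta)(g+h)}$. Since $1_{Z_{h-1}\le2}\le1_{Z_{g-1}\le2}$, this value of $g$ contributes $\ll e^{-\delta(g+h)}$. Summing over $g$ proves (10).

By Markov's inequality, with probability $1-O(e^{-\delta H})$ we have
$$\sum_{h>H}(Z'_h+X_h)1_{Z_{h-1}\le2}\le1.$$
On this event, induction gives $X_h\le1$ and $Z_h\le2$ for every $h>H$. The trivial pair contributes $1$ to $Z_h$, so no pair has weight above $1$. ∎

### 3.3. The size of an admissible shape

**Lemma 9.** *Suppose the conclusion of Lemma 8 holds. Then every nontrivial admissible shape $F$ satisfies $|F|\le(2h(F))^{14/39}$.*

*Proof.* Splitting $F$ repeatedly gives a binary tree of admissible shapes, with $|F|$ trivial shapes as its leaves. Call the other vertices *nodes*. The type of a node $u$ is the type of its pair of children. Name the children $u0$ and $u1$ as in §3.2, and give them the codes assigned there. Give the root the standard code. Write $v\prec u$ if $v$ is a proper descendant of $u$.

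**Step 1: combining the inequalities of Lemma 8.** For a node $v$ with code length $m_v$, put $s_v(i)=\ell_i-\gamma$ for $i\le m_v$, and $s_v(i)=0$ for $i>m_v$. Put
$$g_v=-\log w(v)=\sum_is_v(i)-1.$$
For leaves put $m_v=0$, $s_v=0$ and $g_v=0$.

Lemma 8, applied to the children of a node $u$, gives $\sum_{v\prec u}g_v\ge0$. If $u$ has the standard code, Lemma 8 applied to $(u,\{\varnothing\})$ also gives $\sum_{v\preceq u}g_v\ge0$.

Define multipliers by $Y_{\rm root}=1$ and $Y_{uj}=y_jY_u$, where
$$(y_0,y_1)=\begin{cases}(3.02,\ 3.98)&\text{if }u\text{ has Type I or II},\\(3.45,\ 3.45)&\text{if }u\text{ has Type III}.\end{cases}$$
Telescoping along paths from the root gives
$$\sum_vY_vg_v=\sum_vg_v+\sum_{u\text{ node}}\Bigl((Y_{u0}-Y_u)\sum_{v\prec u}g_v+(Y_{u1}-Y_{u0})\sum_{v\preceq u1}g_v\Bigr).$$
This is nonnegative, since $Y_u\le Y_{u0}\le Y_{u1}$, and $u1$ is a leaf or has the standard code whenever $Y_{u1}\ne Y_{u0}$.

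If $u$ has Type III and its children have height $h$, put
$$t_u(i)=-0.03\quad(1\le i\le2h/3),\qquad t_u(i)=0.06\quad(2h/3<i\le h).$$
In all other cases put $t_u(i)=0$. Then $\sum_it_u(i)\ge0$ for every $u$. Consequently
$$\sum_{v\text{ node}}Y_v\le\sum_{i\le h(F)}\ \sum_vY_v\bigl(s_v(i)+t_v(i)\bigr).\tag{12}$$

**Step 2: the contribution of one index.** Define
$$\mu_0(q)=\log\frac1q-\gamma,\qquad\mu_1(q)=\log\frac2{1-q}-\gamma,\qquad b=\mu_1(e^{-\gamma})=\log\frac2{e^\gamma-1}.$$
Note that $\mu_0(e^{-\gamma})=0$. We show that the inner sum on the right of (12) is at most $b$.

Fix $i$. Put $S_v=0$ for leaves. For nodes put
$$T_u=y_0S_{u0}+y_1S_{u1}+t_u(i),\qquad S_u=s_u(i)+T_u.$$
The sum to be bounded is $S_{\rm root}$. Let $q(v)$ be the parameter at $i$ in the code of $v$ if $i\le m_v$, and let $q(v)=e^{-\gamma}$ otherwise. We prove by induction from the leaves that
$$S_v\le\begin{cases}\mu_0(q(v))&\text{if }i\notin\operatorname{supp}v,\\ \mu_1(q(v))&\text{if }i\in\operatorname{supp}v.\end{cases}\tag{13}$$
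This holds for leaves. Suppose it holds for the children of $u$, and let $n\in\{0,1,2\}$ count the children whose supports contain $i$. We first show that $T_u\le B_n$, where
$$B_0=0,\qquad B_1=b+\gamma-\log2,\qquad B_2=b+\gamma.$$

If $n=0$ and $u$ has Type I or II, both children have $q=e^{-\gamma}$, so $T_u\le0$. The same holds in Type III when $i$ exceeds the children's height $h$.

The table lists all remaining cases. In Type II with $i>g$, and in Type III with $i>2h/3$, the two relations agree at $i$ and $i$ exceeds the heights of all grandchildren. Thus $n=1$ cannot occur in those ranges. Numerical values are given at $\gamma=1$, where
$$b=0.151822\ldots,\qquad B_1=0.458675\ldots,\qquad B_2=1.151822\ldots.$$

| Type and range | $n$ | Bound for $T_u$ from (13) | Less than |
|---|---|---|---|
| I, II; $i\notin\operatorname{supp}u1$ | 1 | $3.02b$ | $0.4586$ |
| I, II; $i\in\operatorname{supp}u1$, $i\le m_{u0}$ | 1 | $3.02\mu_0(0.3861)+3.98b$ | $0.4583$ |
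| same | 2 | $3.02\mu_1(0.3861)+3.98b$ | $1.1511$ |
| II; $i>g$ | 2 | $7b$ | $1.0628$ |
| III; $i\le2h/3$ | 0 | $6.9\mu_0(0.38)-0.03$ | $-0.25$ |
| same | 1 | $3.45(\mu_0(0.38)+\mu_1(0.38))-0.03$ | $0.4488$ |
| same | 2 | $6.9\mu_1(0.38)-0.03$ | $1.1512$ |
| III; $2h/3<i\le h$ | 0 | $6.9\mu_0(0.3714)+0.06$ | $-0.005$ |
| same | 2 | $6.9\mu_1(0.3714)+0.06$ | $1.1462$ |

Each bound is strictly less than $B_n$ at $\gamma=1$. By continuity this remains true for our $\gamma$, as does $7b<2$. Hence $T_u\le B_n$.

We now deduce (13) for $u$.

- If $i>m_u$, then $i>2h(u)/3$, so $n=0$. Thus $S_u\le0$, which suffices because $q(u)=e^{-\gamma}$.
- If $i\le m_u$ and $n=0$, then $s_u(i)$ equals the right side of (13), and $T_u\le0$.
- If $i\le m_u$ and $n\ge1$, then $i\in\operatorname{supp}u$. Here $s_u(i)$ is $\log2-\gamma$ for $n=1$ and $-\gamma$ for $n=2$. So $S_u\le b\le\mu_1(q(u))$, since $q(u)\ge e^{-\gamma}$.

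This completes the induction. The root has the standard code, so $S_{\rm root}\le b$.

**Step 3: counting leaves.** By (12) and Step 2, the multipliers of the nodes sum to at most $b\,h(F)$. Since $y_0+y_1\le7$,
$$\sum_{v\text{ leaf}}Y_v\le7b\,h(F)\le2h(F).$$
Also
$$3.02^{-0.56}+3.98^{-0.56}<0.53852+0.46139<1,\qquad2\cdot3.45^{-0.56}<0.9997.$$
Induction on the tree therefore gives $\sum_{v\text{ leaf}}Y_v^{-14/25}\le1$. By Hölder's inequality,
$$|F|\le\Bigl(\sum_{v\text{ leaf}}Y_v\Bigr)^{14/39}\Bigl(\sum_{v\text{ leaf}}Y_v^{-14/25}\Bigr)^{25/39}\le(2h(F))^{14/39}.\qquad∎$$

*Proof of Proposition 6.* Assume the conclusions of Lemmas 7 and 8. In any cluster of subsets of $\{1,\dots,N\}$, a proportion at least $2^{-H}$ of the members have the same intersection with $\{1,\dots,H\}$. The reduction of this subfamily has support in $(H,N]$, so it is admissible. Now apply Lemma 9. ∎

### 3.4. The upper bounds in Theorems 1 and 2

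Fix $\varepsilon>0$ and take $u$ from (K). For $n\le x$, let $n'$ be the product of the distinct primes $p\le x^{1/u}$ dividing $n$. The divisors of $n'$ in any interval $(e^t,e^{t+1}]$ correspond to a cluster. For all but $o(x)$ values of $n$, the integer $n'$ has at most $2\log\log x$ prime factors. So Proposition 6 and (K) give
$$\Delta(n')\ll_\varepsilon(\log\log x)^{14/39}$$
for all but $3\varepsilon x$ integers $n\le x$, when $x$ is large.

Let $\Omega$ and $\omega$ count prime factors with and without multiplicity. Every divisor of $n$ is the product of a divisor of $n'$ and a divisor of $n/n'$. Hence
$$\Delta(n)\le2^{\Omega(n/n')}\Delta(n'),\qquad\Omega(n/n')\le u+\Omega(n)-\omega(n).$$
The mean of $\Omega-\omega$ on $[1,x]$ is at most $\sum_p1/(p(p-1))<1$. So $\Omega(n/n')\le u+1/\varepsilon$ with at most $\varepsilon x$ exceptions. Thus $\Delta(n)\ll_\varepsilon(\log\log x)^{14/39}$ for all but $4\varepsilon x$ integers $n\le x$. Since $\varepsilon$ is arbitrary, Theorem 1 follows.

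By (F), we now have $\zeta_+\le14/39$. Next we use the tensor power argument of [5, 8]. For positive $c<\beta_k$ and $c'<\beta_l$, take unions of $k$ subsets with equal sums in $[D^c,D]$ and $l$ subsets with equal sums in $[(D^c/2)^{c'},D^c/2]$. This shows that $\beta_{kl}\ge\beta_k\beta_l$. Considering the powers of a fixed $k$, we obtain
$$\frac{\log k}{\log(1/\beta_k)}\le\zeta_+\le\frac{14}{39}.$$
Hence $\beta_k\le k^{-39/14}$, which completes the proof of Theorem 2. ∎
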